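\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newcommand{\BH}{\mathbb{H}}\newcommand{\BR}{\mathbb{R}}
\newcommand{\BP}{\mathbb{P}}\newcommand{\BF}{\mathbb{F}}
\newcommand{\RA}{\mathbf{A}}\newcommand{\hh}{\mathbf{h}}
\newcommand{\Nm}{\mathbf{N}}\newcommand{\pp}{\mathfrak{p}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CG}{\mathcal{G}}
\newcommand{\CE}{\mathcal{E}}\newcommand{\CF}{\mathcal{F}}
\newcommand{\CX}{\mathcal{X}}\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\CW}{\mathcal{W}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
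\newtheorem{setting}[theorem]{Setting}

\title{The geometric sieve and arithmetic purity for K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Ekedahl's geometric sieve for the Zariski dense orbits of large automorphism groups of K3 and Enriques surfaces. The Fermat quartic and the general Enriques surface are covered. It follows that such an orbit stays equidistributed in the adelic space, off the archimedean and the bad places, when finitely many points are removed from the surface. Off the same places, we answer Wittenberg's question on the purity of strong approximation for these K3 surfaces, punctured at points with dense orbit.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and main theorem}
Let $X$ be a smooth proper variety over a number field $k$, let $Z\subset X$ be closed of codimension at least two, and put $W:=X\setminus Z$. A rational point should reduce into $Z$ modulo a prime $\pp$ with probability $O(\Nm\pp^{-2})$, so the removal of $Z$ should matter little. Wittenberg \cite[Question 2.11]{Wit} asks whether strong approximation passes from $X$ to $W$. Huang \cite[Principle 1.3]{Hua} formulates the quantitative version, \emph{purity of equidistribution}, and proves it for split toric varieties over $\mathbb{Q}$ with globally generated anticanonical bundle. The essential step is the \emph{geometric sieve}: few points reduce into $Z$ modulo any large prime. For affine space this is due to Ekedahl \cite{Eke}, and for projective quadrics to Browning and Heath-Brown \cite{BHB}.

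Wittenberg's question has been answered for many linear groups \cite{CLX,CH}, proper toric varieties \cite{WXZ}, complete intersections of large dimension \cite{Zh1}, cubic hypersurfaces, and del Pezzo surfaces of degree $2$, $3$ or $4$ \cite{Zh2}. All these varieties are rationally connected, and the proofs move a point along a rational curve or an orbit of an algebraic group.

A K3 surface has no moving rational curves and no automorphism group of positive dimension. Its discrete automorphism group may be large, but an orbit is expected to contain only $(\log B)^{O(1)}$ points of height at most $B$, while the primes to be sieved go up to a power of $B$. The simplest problem with this feature is the conjecture of Ailon and Rudnick \cite{AR} that $\gcd(2^n-1,3^n-1)=1$ infinitely often. In such situations Vojta's conjecture bounds the greatest common divisor by $B^{\varepsilon}$ (see \cite{Sil}, and \cite{BCZ} for an unconditional case). The sieve requires it to be bounded for most points. We prove this for the following surfaces.

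\begin{setting}\label{set:X}
Let $X$ be a smooth projective surface over $k$ such that $\overline{X}:=X\times_k\overline{k}$ is
\begin{enumerate}
\item[(a)] a K3 surface with two distinct genus one fibrations, whose Jacobians have Mordell--Weil ranks at least $4$ and at least $1$ respectively; or
\item[(b)] a K3 surface of Picard number at least $5$, or an Enriques surface, which contains no smooth rational curve.
\end{enumerate}
Let $\Gamma\subset\Aut(\overline{X})$ be a subgroup of finite index whose elements are defined over $k$. Let $S$ be a finite set of places, containing the archimedean ones, such that $\Gamma$ acts on a smooth projective model $\CX$ of $X$ over $\CO_S$.
\end{setting}

As $\Aut(\overline{X})$ is finitely generated, $\Gamma$ and $S$ exist after a finite extension of $k$. The general Enriques surface is of type (b). The Fermat quartic is of type (a): the planes through one of its lines give a fibration with two fibres having three components and eight having two, so of rank $20-2-12=6$.

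Fix an ample class $H_X$ and put $\deg\gamma:=H_X\cdot\gamma^*H_X$. We have $\#\{\gamma\in\Gamma:\deg\gamma\leqslant D\}\asymp D^{\delta}$, where the critical exponent $\delta$ is greater than $2$ (see \S\ref{se:glossary}). The \emph{density} and \emph{upper density} of a subset of $\Gamma$ refer to these sets as $D\to\infty$. For $x\in X(k)$, let $\mu_x$ be the probability measure on $X(\RA_k^S)=\prod_{\pp\notin S}\CX(\CO_\pp)$ which induces the uniform measure on the orbit of $x$ in $\CX(\CO_S/\mathfrak{l})$ for every non-zero ideal $\mathfrak{l}$.

\begin{mainthm}
In Setting \ref{set:X}, let $Z\subset X$ be closed of codimension at least two, and let $W:=X\setminus Z$.
\begin{enumerate}
\item Let $x\in X(k)$ have Zariski dense $\Gamma$-orbit. Then $W(\RA_k^S)$ has full $\mu_x$-measure, and the points $\gamma x\in W(k)$, ordered by $\deg\gamma$, are equidistributed in $W(\RA_k^S)$ with respect to $\mu_x$.
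\item Assume that every geometric point of $Z$ has Zariski dense $\Gamma$-orbit. If $X$ satisfies strong approximation off $S$, then so does $W$. For K3 surfaces the same holds with Brauer--Manin obstruction.
\end{enumerate}
\end{mainthm}

In case (b), the assumption in (2) excludes only finitely many geometric points of $X$, by Corollary \ref{co:dense} and a theorem of Cantat and Dujardin \cite{CD}.

\subsection{Results on the geometric sieve and on orbits modulo primes}
Let $\CZ$ be the closure of $Z$ in $\CX$, and let $\CW:=\CX\setminus\CZ$.

\begin{theorem}[Geometric sieve]\label{thm:sieve}
In Setting \ref{set:X}, let $x\in X(k)$ have Zariski dense orbit, and let $Z\subset X$ be any closed subset of codimension at least two. Then the upper density of
$$\{\gamma\in\Gamma:\gamma x \bmod\pp\in\CZ(\BF_\pp)\text{ for some }\pp\notin S\text{ with }\Nm\pp>M\}$$
tends to $0$ as $M\to\infty$.
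\end{theorem}

Thus, for $S$ large, a proportion close to $1$ of the orbit is $S$-integral on $W$. This is a quantitative form, for these surfaces, of the puncturing problem of Hassett and Tschinkel \cite{HT}; see \cite{BJL} for a recent discussion of that problem. The method also shows that orbits modulo primes are usually much larger than curves.

\begin{theorem}\label{thm:modp}
In Setting \ref{set:X}, let $x\in X(k)$ have Zariski dense orbit. Then for every $\varepsilon>0$,
$$\#\{\pp\notin S:\#(\Gamma x\bmod\pp)\leqslant N\}\ll_{x,\varepsilon}N^{\frac12+\frac1\delta+\varepsilon}.$$
In particular $\sum_{\pp\notin S}1/\#(\Gamma x\bmod \pp)$ converges.
\end{theorem}

On a general Enriques surface $\delta=8$, so the orbit has at least $\Nm\pp^{8/5-\varepsilon}$ points for a set of primes of density one.

\subsection{Application to fibrations}
The following is the analogue of \cite[Theorem 1.6 (2b)]{Hua} over these bases. A scheme over a perfect field is \emph{pseudo-split} if each element of the absolute Galois group fixes a geometric irreducible component of multiplicity one.

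\begin{theorem}\label{thm:fibration}
Let $X$ and $x$ be as in Theorem \ref{thm:sieve}. Let $f:V\to X$ be a dominant morphism from a smooth proper variety, with geometrically integral generic fibre and pseudo-split fibres in codimension one. Then the set of $\gamma\in\Gamma$ such that $f^{-1}(\gamma x)$ has a $k_\pp$-point for all $\pp\notin S$ has density $\mu_x(f(V(\RA_k^S)))$. This number tends to $1$ as $S$ increases.
\end{theorem}

\subsection{Methods, strategy and limits}
\subsubsection{An auxiliary curve}
Let $z\in Z$. Writing $\gamma=g\,m\,g'^{-1}$ turns $\gamma x\equiv z$ into a congruence between a point of the orbit of $x$ and a point of the orbit of $z$. Through $N$ points of logarithmic height $A$ there passes a curve of degree $O(\sqrt N)$ and height $O(A\sqrt N)$. A point of height $A$ off this curve is congruent to one of them modulo only $O(A\sqrt{N})$ primes. An orbit has about $A^\delta$ points of height $A$, so there is a saving when $\delta>2$. This is a two-dimensional relative of Gallagher's larger sieve \cite{Gal}. The use of Siegel's lemma on a small sample of points comes from Walsh \cite{Wal}.

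\subsubsection{Orbits do not concentrate}
We must show that an orbit accumulates neither on few points nor on the auxiliary curve. For points we use Baragar's vector heights \cite{Bar} and their expansion under $\Gamma$, in the spirit of \cite{CD,FT}. For curves we intersect translates, as in the zero estimates of Masser and W\"ustholz \cite{MW}.

\subsubsection{One scale for each prime}
We use no level of distribution and no spectral gap. Each prime is treated at the first scale at which one of the two orbits begins to repeat modulo it. At that scale there are few such primes, and at the preceding scale the other orbit is still well spread.

\subsubsection{What is not proved}
We do not settle Wittenberg's question for all proper varieties, or for all K3 surfaces. Like the question itself, part (2) of the Main Theorem is an implication: strong approximation for $X$ is assumed. Nothing is claimed at the places of $S$. The points are ordered by $\deg\gamma$ rather than by height, and Theorem \ref{thm:sieve} has no rate. The method does not apply when $\delta\leqslant2$, for instance to the very general surface of degree $(2,2,2)$ in $(\BP^1)^3$.

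\subsection{Structure of the article}
In \S\ref{se:glossary} we collect facts on discrete groups and pass to a more general setting. Section \ref{se:count} counts automorphisms. Sections \ref{se:heights} and \ref{se:curves} prove non-concentration on points and on curves. Theorems \ref{thm:sieve} and \ref{thm:modp} are proved in \S\ref{se:sieve}, and the Main Theorem and Theorem \ref{thm:fibration} in \S\ref{se:appl}.

\section{Terminology and preliminaries}\label{se:glossary}
\subsection{Notation and conventions}
Let $Y\subset\BP^n_k$ be a geometrically integral surface, possibly singular, with hyperplane class $H$ and logarithmic height $h$. Two points of $Y(k)$ are \emph{congruent modulo $\pp$} if they have the same image in $\BP^n(\BF_\pp)$. A \emph{curve} is a reduced closed subset of $\overline Y$ of pure dimension one, possibly empty. A \emph{family} is a finite list, in which repetitions are counted.

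Let $\Gamma\subset\Aut_k(Y)$, and let $\Lambda\subset\Pic(Y)$ be a $\Gamma$-stable free subgroup of finite rank which contains $H$ and on which the intersection form has signature $(1,\operatorname{rank}\Lambda-1)$. The group $\Gamma$ acts by push-forward on $\Lambda_\BR$ and on the hyperbolic space
$$\BH:=\{y\in\Lambda_\BR:y\cdot y=1,\ y\cdot H>0\}.$$
Let $d$ be the distance on $\BH$ and let $o\in\BH$ be proportional to $H$. We put
$$|\gamma|:=e^{d(o,\gamma o)}=|\gamma^{-1}|,\qquad \Gamma(R):=\{\gamma\in\Gamma:|\gamma|\leqslant R\}.$$
Each $y\in\BH$ defines a Euclidean norm on $\Lambda_\BR$ by $\|v\|_y^2:=2(v\cdot y)^2-v\cdot v$. With $\|v\|:=\|v\|_o$, we have
\begin{equation}\label{eq:norms}
\|\gamma^{-1}v\|=\|v\|_{\gamma o},\qquad \|v\|_{y'}\leqslant e^{d(y,y')}\|v\|_y,\qquad |v\cdot v'|\leqslant\|v\|_y\|v'\|_y .
\end{equation}
We identify $\partial\BH$ with the set of isotropic vectors $\xi$ such that $\xi\cdot o=1$.

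\begin{setting}\label{set:Y}
With this notation, assume that $\Gamma\to\mathrm{O}(\Lambda)$ has finite kernel, that the action on $\BH$ is geometrically finite, that its limit set spans $\Lambda_\BR$, and that its critical exponent $\delta$ is greater than $2$.
\end{setting}

\subsection{Geometrically finite groups}
In Setting \ref{set:Y} the group $\Gamma$ is finitely generated, and we use three known facts.
\begin{itemize}
\item[\textbf{(F1)}] (Roblin \cite{Rob}.) We have $\#\Gamma(R)\asymp R^\delta$ for $R\geqslant1$. A coset of a subgroup of finite index $m$ contains a proportion $1/m+o(1)$ of $\Gamma(R)$ as $R\to\infty$. This holds for every non-elementary geometrically finite group and every base point.

\item[\textbf{(F2)}] (See \cite{Bow}, and \cite{DOP} for the inequality $r<2\delta$.) Let $\mathcal{C}$ be a closed metric neighbourhood of the convex hull of the limit set, containing $o$. There is a $\Gamma$-stable collection of open horoballs, in finitely many orbits, missing $o$ and at mutual distance at least $2$, whose complement in $\mathcal{C}$ is $\Gamma$-cocompact. The stabiliser $P$ of one of them acts cocompactly on the part of its boundary in $\mathcal{C}$. It is virtually abelian of rank $r<2\delta$, and $1+\operatorname{length}(p)\asymp|p|^{1/2}$ for a word length on $P$.

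\item[\textbf{(F3)}] Let $\mu_{\mathrm{PS}}$ be the Patterson--Sullivan measure on $\partial\BH$. The \emph{shadow} of $\gamma$ is the set of endpoints of the rays from $o$ which pass within a fixed large distance of $\gamma o$. It has measure $\asymp|\gamma|^{-\delta}$, and the shadows with $e^i\leqslant|\gamma|<e^{i+1}$ have bounded overlap \cite{Sul}. The $\kappa$-neighbourhood of a hypersphere of $\partial\BH$ has measure bounded by a constant times a fixed positive power of $\kappa$, uniformly in the hypersphere \cite[Theorem 1.9 and \S3]{DFSU}.
\end{itemize}
A slab of width $\kappa$ meets $\partial\BH$ within distance $O(\kappa^{1/2})$ of a hypersphere. So there is $0<c<\delta$ such that, for all $v\neq0$ and $\kappa>0$,
\begin{equation}\label{eq:decay}
\mu_{\mathrm{PS}}\{\xi:|v\cdot\xi|\leqslant\kappa\|v\|\}\ll\kappa^{c}.
\end{equation}
When $\Gamma$ acts as a lattice, $\mu_{\mathrm{PS}}$ is the round measure and \eqref{eq:decay} is elementary.

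\subsection{K3 and Enriques surfaces}
Our reference for K3 surfaces is \cite{Huy}.

\begin{lemma}\label{le:reduction}
Let $X,\Gamma$ be as in Setting \ref{set:X}. After a finite extension of $k$ there is a $\Gamma$-equivariant birational morphism $\pi:X\to Y$, with $Y$ as in Setting \ref{set:Y}. Moreover $\deg\gamma\asymp|\gamma|$.
\end{lemma}
\begin{proof}
Extend $k$ so that $\Pic(X)=\Pic(\overline X)$. The action of $\Gamma$ on $\Pic(X)_\BR$ has finite kernel. In case (b) its image is a lattice, by the Torelli theorem (see \cite[Chapter 15]{Huy} and \cite{Dol}). Take $Y=X$ and $\Lambda=2\Pic(X)$. Then $\delta=\operatorname{rank}\Lambda-2\geqslant3$.

In case (a), the action on the hyperbolic space of $\Pic(X)$ is geometrically finite. This is a consequence of Sterk's rational polyhedral fundamental domain; see \cite{Kik}. Translations along the two fibrations give parabolic subgroups with different fixed points, one of rank at least $4$. So $\Gamma$ is non-elementary, and $\delta>2$ by the inequality in (F2).

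Let $F$ be the class of a fibre of the first fibration, and let $\Lambda$ be generated by $\Gamma F$. The limit set is the closure of the orbit of the ray of $F$, so it spans $\Lambda_\BR$. Let $H_0$ be the sum of finitely many classes $\gamma F$ spanning $\Lambda_\BR$. It is nef and big, and an irreducible curve is orthogonal to $H_0$ exactly when it is orthogonal to $\Lambda$. A multiple of $H_0$ therefore contracts a $\Gamma$-stable set of curves to rational double points. Both $\Gamma$ and $\Lambda$ descend to the contraction $Y$. The kernel of $\Gamma\to \mathrm{O}(\Lambda)$ fixes a class of positive square, so it is finite. Restriction to the totally geodesic subspace $\BH$ preserves geometric finiteness and $\delta$.

The last assertion follows by a change of base point.
\end{proof}

From now until the end of \S\ref{se:sieve} we work in Setting \ref{set:Y}, and implied constants may depend on it.

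\section{Counting automorphisms}\label{se:count}
\subsection{Expansion and contraction of a vector}
\begin{lemma}\label{le:vector}
Uniformly for $v\in\Lambda_\BR\setminus\{0\}$, $R,K\geqslant1$ and $\kappa>0$,
\begin{align}
\#\{\gamma\in\Gamma(R):\|\gamma v\|\leqslant\kappa R\|v\|\}&\ll\kappa^cR^\delta,\label{eq:expand}\\
\#\{\gamma\in\Gamma(R):\|\gamma v\|\leqslant KR^{-1}\|v\|\}&\ll K^{2\delta}.\label{eq:contract}
\end{align}
\end{lemma}
\begin{proof}
By inversion and \eqref{eq:norms} we may replace $\|\gamma v\|$ by $\|v\|_{\gamma o}$. If $\xi$ lies in the shadow of $\gamma$, then $\|\xi\|_{\gamma o}\ll|\gamma|^{-1}$. So the shadow of an element counted in \eqref{eq:expand} lies in the set where $|v\cdot\xi|\ll\kappa R|\gamma|^{-1}\|v\|$. By (F3) and \eqref{eq:decay}, there are $O(e^{\delta i}(\kappa Re^{-i})^c)$ such elements with $e^i\leqslant|\gamma|<e^{i+1}$. Summing over $0\leqslant i\leqslant\log R$ ggives \eqref{eq:expand}.

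Let $y=\gamma o$ and $y'=\gamma'o$ come from two elements counted in \eqref{eq:contract}. Along a geodesic $y(t)$, the function $\phi(t)=v\cdot y(t)$ satisfies $\phi''=\phi$, so $\|v\|_{y(t)}^2$ is convex. Hence the norm of $v$ is at most $KR^{-1}\|v\|$ on the whole segment $[y,y']$. By \eqref{eq:norms}, $d(o,[y,y'])\geqslant\log(R/K)$. Since triangles are thin,
$$d(y,y')\leqslant d(o,y)+d(o,y')-2d(o,[y,y'])+O(1)\leqslant2\log K+O(1).$$
Thus $|\gamma^{-1}\gamma'|\ll K^2$, and (F1) gives \eqref{eq:contract}.
\end{proof}

\subsection{Excursions into cusps}
For $1\leqslant T\leqslant|\gamma|$, let $y_\gamma(T)$ be the point of $[o,\gamma o]$ at distance $\log T$ from $o$.

\begin{lemma}\label{le:cusp}
After decreasing $c$, the following hold.
\begin{enumerate}
\item Uniformly for $D,T,L\geqslant1$, there are $O(L^{-c}D^\delta)$ elements $\gamma\in\Gamma(D)$ with $|\gamma|\geqslant T$ and $d(y_\gamma(T),\Gamma o)>\log L$.
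\item There is a finite subset of $\Gamma$ in whose elements every $\gamma$ is a word $s_1\cdots s_m$ with $m\ll|\gamma|$ and $|s_1\cdots s_i|\ll|\gamma|^2$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parametrise $[o,\gamma o]\subset\mathcal{C}$ by arc length. Mark its two ends, and every integer time at which it lies outside the horoballs. At each marked time $t$ choose $g_t\in\Gamma$ with $g_to$ at bounded distance from the corresponding point, taking $1$ and $\gamma$ at the ends.

Let $t<t'$ be consecutive marks. Either $t'-t\leqslant1$, or both points are within distance $1$ of the boundary of a single horoball. By (F2) there is a fixed finite set $\Sigma$ such that $g_t^{-1}g_{t'}$ lies in $\Sigma$ or in $\Sigma P\Sigma$, where $P$ runs over finitely many stabilisers. Let $r<2\delta$ bound their ranks.

For (1), take consecutive marks with $t\leqslant\log T\leqslant t'$, and put $\ell:=\lfloor t'-t\rfloor$. Then $\ell\geqslant\log L-O(1)$, and for given $\ell$ there are $O(\ell+1)$ values of $t$. The three factors of $\gamma=g_t\cdot g_t^{-1}g_{t'}\cdot g_{t'}^{-1}\gamma$ can be chosen in $O(e^{\delta t})$, $O(e^{r\ell/2})$ and $O(D^\delta e^{-\delta(t+\ell)})$ ways. It remains to sum $(\ell+1)e^{-(\delta-r/2)\ell}D^\delta$ over $\ell$.

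For (2), there are $O(1+\log|\gamma|)$ marks, and all the elements $g_t$ and $p\in P$ which occur have size $O(|\gamma|)$. Write each $p$ as a shortest word in $P$. It has length $O(|\gamma|^{1/2})$, so its initial segments have size $O(|\gamma|)$.
\end{proof}

\section{Heights along an orbit}\label{se:heights}
\subsection{Vector heights}
Choose Weil heights $h_L$ depending linearly on $L\in\Lambda$. For $w\in Y(k)$ and for a curve $C$, define $\hh(w),[C]\in\Lambda_\BR$ by
$$\hh(w)\cdot L=h_L(w),\qquad [C]\cdot L=\deg(L|_C).$$
For each $L$ the classes $mH\pm L$ are ample when $m$ is large. Therefore
\begin{equation}\label{eq:compare}
1+\|\hh(w)\|\asymp1+h(w),\qquad\|[C]\|\asymp\deg C.
\end{equation}
We have $[\gamma C]=\gamma[C]$, so $\deg\gamma C\ll|\gamma|\deg C$.

\begin{lemma}\label{le:height}
Uniformly in $\gamma\in\Gamma$ and $w\in Y(k)$, we have $\|\hh(\gamma w)-\gamma\hh(w)\|\ll|\gamma|^3$.
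\end{lemma}
\begin{proof}
Take the word of Lemma \ref{le:cusp} (2), and put $w_i:=s_{i+1}\cdots s_mw$. The difference equals
$$\sum_{i=1}^m s_1\cdots s_{i-1}\bigl(\hh(s_iw_i)-s_i\hh(w_i)\bigr).$$
Each bracket is bounded, by the functoriality of heights.
\end{proof}

\begin{corollary}\label{co:dense}
All but finitely many points of $Y(k)$ have infinite orbit. Every infinite orbit is Zariski dense.
\end{corollary}
\begin{proof}
By (F1) and \eqref{eq:expand} there is $R$ such that every $v\neq0$ satisfies $\|\gamma v\|>3\|v\|$ for some $\gamma\in\Gamma(R)$. By Lemma \ref{le:height}, once $\|\hh(w)\|$ is large it can be doubled within the orbit. Northcott's theorem gives the first claim. If an orbit closure had dimension one, its curve part would give a non-zero $\Gamma$-fixed vector. This contradicts the choice of $R$.
\end{proof}

\subsection{Regular elements}
We introduce a large integer $j_0$ and a large real number $s$. For $j\geqslant j_0$, put
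$$T_j:=e^{s+j^2},\qquad R_j:=e^{2j-1},\qquad L_j:=e^{j^{1/4}},\qquad\kappa_j:=e^{-j^{1/2}}.$$
Then $T_j=R_jT_{j-1}$. The symbol $o(1)$ in an exponent refers to $j\to\infty$, with $j_0$, $s$ and the chosen points fixed. In particular $R_j$ and $\prod_{i\leqslant j}(2L_i/\kappa_i)$ are $T_j^{o(1)}$.

Let $z\in Y(k)$ have infinite orbit. Given $g_{j_0},\dots,g_j\in\Gamma$, write $z_i:=g_i^{-1}z$ and $a_i:=g_{i-1}^{-1}g_i$. We call this sequence a \emph{chain} for $z$ if
\begin{align}
&|g_i|\leqslant L_iT_i\quad(j_0\leqslant i\leqslant j),\qquad |a_i|\leqslant L_i^2R_i\quad(j_0<i\leqslant j),\label{eq:C1}\\
&\|\hh(z_{j_0})\|\geqslant R_{j_0+1}^4,\label{eq:C2}\\
&\|a_i^{-1}\hh(z_{i-1})\|\geqslant\kappa_iR_i\|\hh(z_{i-1})\|\quad(j_0<i\leqslant j).\label{eq:C3}
\end{align}
Let $\CG_j(z)$ be the set of last terms $g_j$ of chains, and let $\CF_j(z)$ be the family $(g^{-1}z)_{g\in\CG_j(z)}$.

Whenever $T_j\leqslant|\gamma|$, choose $\gamma_j\in\Gamma$ with $\gamma_jo$ nearest to $y_\gamma(T_j)$. We say that $\gamma$ is \emph{$z$-regular} if, for all such $j\geqslant j_0$, the sequence $\gamma_{j_0},\dots,\gamma_j$ is a chain for $z$ and
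\begin{equation}\label{eq:near}
d(\gamma_jo,y_\gamma(T_j))\leqslant\log L_j.
\end{equation}

\begin{proposition}\label{prop:regular}
Let $0<\varepsilon<\frac12$. Take $j_0$ large in terms of $\varepsilon$, and then $s$ large in terms of $\varepsilon,j_0,z$. Then:
\begin{enumerate}
\item For every $D\geqslant1$, at most $\varepsilon\#\Gamma(D)$ elements of $\Gamma(D)$ are not $z$-regular.
\item We have $\#\CG_j(z)=T_j^{\delta+o(1)}$.
\item Each point of $\CF_j(z)$ has height at most $T_j^{1+o(1)}$ and occurs at most $T_j^{o(1)}$ times.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By Lemma \ref{le:cusp} (1), the proportion of elements violating \eqref{eq:near} for some $j$ is $O(\sum_{j\geqslant j_0}L_j^{-c})$. The other elements satisfy \eqref{eq:C1} and $|\gamma_j^{-1}\gamma|\leqslant L_jD/T_j$.

To count those violating \eqref{eq:C3} at the index $j$, write $\gamma=\gamma_{j-1}\cdot a_j\cdot\gamma_j^{-1}\gamma$. Fix the outer factors and apply \eqref{eq:expand} to $a_j^{-1}$. This gives $O(L_j^{4\delta}\kappa_j^cD^\delta)$ elements. The two series in $j$ converge and do not involve $s$, so they contribute a proportion at most $\varepsilon/2$ for $j_0$ large.

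By Northcott's theorem, the $g$ with $\|\hh(g^{-1}z)\|<R_{j_0+1}^4$ form finitely many cosets of the stabiliser of $z$. This stabiliser is contained in the stabiliser of $z\bmod\pp$, whose index is finite and tends to infinity with $\Nm\pp$. By (F1) these cosets have density zero. Writing $\gamma=\gamma_{j_0}\cdot\gamma_{j_0}^{-1}\gamma$, we see that the proportion violating \eqref{eq:C2} tends to $0$ as $s\to\infty$, uniformly in $D$.

(2) The upper bound follows from \eqref{eq:C1}. For large $D$, part (1) shows that $\CG_j(z)\cdot\Gamma(L_jD/T_j)$ has $\gg D^\delta$ elements. This gives the lower bound.

(3) Take $j_0$ so large that, for $i>j_0$, we have $\kappa_iR_i\geqslant2e^8$ and the error in Lemma \ref{le:height} is at most $R_i^4$ on $\Gamma(L_i^2R_i)$. Consider a chain, and suppose that $\|\hh(z_{i-1})\|\geqslant R_i^4$. Since $z_i=a_i^{-1}z_{i-1}$, we obtain
\begin{equation}\label{eq:growth}
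\tfrac12\kappa_iR_i\|\hh(z_{i-1})\|\leqslant\|\hh(z_i)\|\leqslant2L_i^2R_i\|\hh(z_{i-1})\|.
\end{equation}
Hence $\|\hh(z_i)\|\geqslant e^8R_i^4=R_{i+1}^4$. By \eqref{eq:C2} and induction, \eqref{eq:growth} holds for all $i$. There are finitely many choices of $g_{j_0}$, so the bound on heights follows.

Applying Lemma \ref{le:height} to $z_{i-1}=a_iz_i$, we also get
$$\|a_i\hh(z_i)\|\leqslant2\|\hh(z_{i-1})\|\leqslant4\kappa_i^{-1}R_i^{-1}\|\hh(z_i)\|.$$
By \eqref{eq:contract}, the point $z_i$ leaves $O((L_i^2/\kappa_i)^{2\delta})$ choices for $a_i$, and each determines $z_{i-1}$. Descending to $i=j_0$, we find that at most $T_j^{o(1)}$ chains have a given $z_j$.
\end{proof}

\section{Counting orbit points on curves}\label{se:curves}
Keep the parameters of Proposition \ref{prop:regular}. The whole of $\CF_j(z)$ lies on a curve of degree $T_j^{\delta/2+o(1)}$. The next result shows that a curve of smaller degree contains little of it.

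\begin{proposition}\label{prop:curves}
For every $\alpha<\delta/2$ there is $\sigma>0$ such that every curve $C$ of degree at most $T_j^\alpha$ contains $O(T_j^{\delta-\sigma})$ members of $\CF_j(z)$. The implied constant is independent of $j$ and $C$.
\end{proposition}
\begin{proof}
For $\alpha<0$ the curve is empty. Fix $0\leqslant\alpha_0<\delta/2$, and choose $0<r<1$ with
\begin{equation}\label{eq:r}
2\alpha_0+r(\delta+2)<\delta.
\end{equation}
It suffices to deduce the statement for any $\alpha\leqslant\alpha_0$ from the statement for $\alpha-r$.

We may assume that $j$ is large. Write $T:=T_j$, and choose $i$ with $T_i=T^{1-r+o(1)}$. By \eqref{eq:C1}, each element of $\CG_j(z)$ is $ga$ with $g\in\CG_i(z)$ and $a\in\Gamma(R)$, where $R:=\prod_{i<l\leqslant j}L_l^2R_l=T^{r+o(1)}$. So it is enough to bound
\begin{equation}\label{eq:incidence}
\sum_{w\in\CF_i(z)}n(w),\qquad n(w):=\#\{a\in\Gamma(R):w\in aC\}.
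\end{equation}
Let $\eta>0$ be small, and put $\kappa:=T^{-\eta}$ and $\lambda:=\kappa^{c/2}$. Call an irreducible curve $E$ \emph{popular} if $E\subset aC$ for at least $\lambda R^\delta$ elements $a\in\Gamma(R)$. Let $C'$ be the union of the popular curves.

\textbf{Step I.} We bound $\deg C'$. Let $E$ be popular. By \eqref{eq:expand}, at least $\frac12\lambda R^\delta$ elements $a\in\Gamma(R)$ satisfy
$$a^{-1}E\subset C,\qquad\|[a^{-1}E]\|>\kappa R\|[E]\|.$$
By \eqref{eq:contract}, a given component of $C$ equals $a^{-1}E$ for $O(\kappa^{-2\delta})$ such pairs $(E,a)$. Summing $\|[a^{-1}E]\|$ over these pairs and using \eqref{eq:compare}, we obtain
$$\lambda\kappa R^{\delta+1}\deg C'\ll\kappa^{-2\delta}\deg C.$$
Thus $\deg C'\leqslant T^{\alpha-r(\delta+1)+O(\eta)+o(1)}$. Since
$$(\alpha-r)(1-r)-\bigl(\alpha-r(\delta+1)\bigr)=r(\delta-\alpha+r)>0,$$
we have $\deg C'\leqslant T_i^{\alpha-r}$ for $\eta$ small. By the statement for $\alpha-r$, the members $w\in C'$ contribute $O(R^\delta T_i^{\delta-\sigma'})$ to \eqref{eq:incidence}, for some $\sigma'>0$.

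\textbf{Step II.} The members with $n(w)\leqslant2\lambda R^\delta$ contribute at most $\lambda T^{\delta+o(1)}$.

\textbf{Step III.} Let $w\notin C'$ with $n(w)>2\lambda R^\delta$. For each $a$ counted by $n(w)$, choose a component $E_a$ of $aC$ through $w$. No $E_a$ is popular. So the number of ordered pairs $(a,a')$ with $E_a\neq E_{a'}$ is at least
$$n(w)\bigl(n(w)-\lambda R^\delta\bigr)\geqslant\lambda R^\delta n(w).$$
By B\'ezout's inequality, a given pair $(a,a')$ arises from at most $\deg(aC)\deg(a'C)\ll R^2T^{2\alpha}$ distinct points $w$. Each point occurs at most $T^{o(1)}$ times in $\CF_i(z)$. These members therefore contribute at most
$$\lambda^{-1}R^{\delta+2}T^{2\alpha+o(1)}=T^{2\alpha+r(\delta+2)+c\eta/2+o(1)}.$$
By \eqref{eq:r}, for $\eta$ small all three contributions save a power of $T$.
\end{proof}

\section{The geometric sieve for orbits}\label{se:sieve}
As $\Gamma$ is finitely generated, it preserves congruence modulo $\pp$ for all but finitely many $\pp$. We discard the exceptions. This section proves the following.

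\begin{theorem}\label{thm:Y}
In Setting \ref{set:Y}, let $x\in Y(k)$ have infinite orbit.
\begin{enumerate}
\item For every $z\in Y(k)$,
$$\lim_{M\to\infty}\limsup_{D\to\infty}D^{-\delta}\,\#\{\gamma\in\Gamma(D):\gamma x\equiv z\bmod\pp\text{ for some }\pp\text{ with }\Nm\pp>M\}=0.$$
\item For every $\varepsilon>0$, there are $O_{x,\varepsilon}(N^{1/2+1/\delta+\varepsilon})$ primes $\pp$ with $\#(\Gamma x\bmod\pp)\leqslant N$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:sieve} and \ref{thm:modp} assuming Theorem \ref{thm:Y}]
It suffices to prove them over a finite extension of $k$. So we may assume that the points of $Z$ are rational and that Lemma \ref{le:reduction} applies. For almost all $\pp$ the map $\pi$ preserves congruences. Apply Theorem \ref{thm:Y} to $\pi(x)$ and to each point of $\pi(Z)$. The series in Theorem \ref{thm:modp} converges because $\frac12+\frac1\delta<1$.
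\end{proof}

\subsection{A larger sieve in dimension two}
Let $\CF$ be a non-empty family in $Y(k)$ and $N\geqslant1$ an integer. A prime $\pp$ is \emph{heavy} for a point $y$, relative to $(\CF,N)$, if more than $\#\CF/N$ members of $\CF$ are congruent to $y$ modulo $\pp$. Otherwise it is \emph{light}.

\begin{proposition}\label{prop:larger}
There is a constant $C_0\geqslant1$, depending only on $k$ and $Y\subset\BP^n$, with the following property. Let $\CE,\CF$ be non-empty families in $Y(k)$ of height at most $A$, where $A\geqslant1$. Suppose that every curve of degree at most $C_0\sqrt N$ contains a proportion at most $\theta$ of $\CE$. Put $Q:=\lceil C_0A\sqrt N\rceil$. Then, relative to $(\CF,N)$:
\begin{enumerate}
\item The proportion of $y\in\CE$ with at least $4Q$ heavy primes is at most $4\theta$.
\item The proportion of pairs $(y,w)\in\CE\times\CF$ which are congruent modulo some prime light for $y$ is at most $3(\theta+Q/N)$.
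\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:Y} assuming Proposition \ref{prop:larger}}
We start with (1). If $z$ has finite orbit, then $\gamma x\equiv z$ makes $x$ congruent to one of finitely many points other than $x$. This happens for finitely many primes. So assume that $z$ has infinite orbit.

Fix $0<\varepsilon<\frac12$, and choose $j_0,s$ so that Proposition \ref{prop:regular} holds for both $x$ and $z$. Fix $\beta$ with $2<\beta<\delta$, and put $N_j:=\lceil T_j^\beta\rceil$. Apply Proposition \ref{prop:curves} with some $\alpha\in(\beta/2,\delta/2)$, and Proposition \ref{prop:larger} (1) with $\CE=\CF=\CF_j(z)$. We find $\sigma>0$ such that:
\begin{itemize}
\item[$(\ast)$] Apart from a proportion $O(T_j^{-\sigma})$, the members of $\CF_j(z)$ have at most $T_j^{1+\beta/2+o(1)}$ heavy primes relative to $(\CF_j(z),N_j)$.
\end{itemize}
The same holds for $x$. We may assume that $\sigma<\beta/2-1$.

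Let $D$ be large, and let $J$ be the largest index with $T_J^2\leqslant\varepsilon D$. At the cost of a proportion $2\varepsilon+O(\varepsilon^\delta)$, we keep only those $\gamma\in\Gamma(D)$ such that $|\gamma|\geqslant\varepsilon D$, $\gamma$ is $z$-regular, and $\gamma':=\gamma^{-1}$ is $x$-regular. For $j_0\leqslant i,j\leqslant J$, put
$$z_j:=\gamma_j^{-1}z\in\CF_j(z),\qquad x_i:=(\gamma'_i)^{-1}x\in\CF_i(x).$$
By \eqref{eq:near}, the point $\gamma\gamma_i'o$ is within $\log L_i$ of the point of $[o,\gamma o]$ at distance $\log T_i$ from $\gamma o$. Since $T_iT_j\leqslant|\gamma|$, we can write
\begin{equation}\label{eq:factor}
\gamma=\gamma_j\,m\,(\gamma'_i)^{-1},\qquad|m|\leqslant L_iL_jD/(T_iT_j).
\end{equation}
The congruence $\gamma x\equiv z$ then reads $mx_i\equiv z_j$. The number of all triples in
$$\CG_j(z)\times\Gamma\bigl(L_iL_jD/(T_iT_j)\bigr)\times\CG_i(x)$$
is $O((L_iL_j)^{2\delta}D^\delta)$.

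Say that $\pp$ is \emph{$z$-heavy at $j$} if it is heavy for $z_j$ relative to $(\CF_j(z),N_j)$, and \emph{$z$-light at $j$} otherwise. Use the same terms for $x$. Fix a large $j_1\geqslant j_0$, independent of $D$. A prime $\pp$ with $\gamma x\equiv z\bmod\pp$ falls under one of three cases.

\textbf{Case I: $\pp$ is $z$-heavy or $x$-heavy at $j_1$.} A single point makes up a proportion at most $T_{j_1}^{-\delta+o(1)}$ of $\CF_{j_1}(z)$ or of $\CF_{j_1}(x)$. This is less than $1/N_{j_1}$ for $j_1$ large. So two distinct points of one of these families are congruent modulo $\pp$. This confines $\pp$ to a finite set, independent of $D$.

\textbf{Case II: for some $j_1<j\leqslant J$, the prime $\pp$ is heavy at $j$ on one side, and light at $j-1$ on both sides.} Suppose that it is $z$-heavy at $j$, the other possibility being symmetric. Use \eqref{eq:factor} with $i=j-1$. The elements $\gamma_j$ which are exceptional in $(\ast)$ account for at most $T_j^{-\sigma+o(1)}D^\delta$ triples.

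Any other $\gamma_j$ allows at most $T_j^{1+\beta/2+o(1)}$ primes $\pp$. Given $\gamma_j$, $m$ and $\pp$, the class of $x_{j-1}$ modulo $\pp$ is determined. As $\pp$ is $x$-light at $j-1$, at most $\#\CG_{j-1}(x)/N_{j-1}$ elements $\gamma'_{j-1}$ are possible. This gives at most
$$T_j^{1+\beta/2+o(1)}N_{j-1}^{-1}D^\delta=T_j^{1-\beta/2+o(1)}D^\delta$$
triples. Summing over $j$, we see that Case II occurs for $O(T_{j_1}^{-\sigma/2}D^\delta)$ elements $\gamma$, with a constant independent of $j_1$ and $D$.

\textbf{Case III: $\pp$ is $z$-light at $J$.} Use \eqref{eq:factor} with $i=j=J$. The maximality of $J$ gives $|m|\leqslant T_J^{o(1)}$. Fix $m$, and take $\CE=m\CF_J(x)$, $\CF=\CF_J(z)$ and $N=N_J$. By Lemma \ref{le:height} we may take $A=T_J^{1+o(1)}$. The map $m^{-1}$ multiplies degrees of curves by at most $T_J^{o(1)}$, so Proposition \ref{prop:curves} gives $\theta\ll T_J^{-\sigma}$.

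Since $mx_J\equiv z_J$, the prime $\pp$ is light for $mx_J$. By Proposition \ref{prop:larger} (2), such pairs form a proportion $O(T_J^{-\sigma})$. Summing over $m$, we find that Case III occurs for at most $T_J^{-\sigma+o(1)}D^\delta$ elements. This is $o(D^\delta)$ as $D\to\infty$.

Now choose $j_1$ so that Case II contributes at most $\varepsilon D^\delta$, and then $M$ beyond the primes of Case I. The upper limit in (1) is then $O(\varepsilon)$, with a constant independent of $\varepsilon$. This proves (1).

For (2), let $N$ be large and let $j$ be least with $N_j\geqslant2N$. Suppose that $\#(\Gamma x\bmod\pp)\leqslant N$. Then $\pp$ is light for at most half of the members of $\CF_j(x)$. So the members which are not exceptional in $(\ast)$, and for which $\pp$ is heavy, form at least a quarter of $\CF_j(x)$. By double counting, the number of such primes is at most $T_j^{1+\beta/2+o(1)}=N^{1/\beta+1/2+o(1)}$. Take $\beta$ close to $\delta$. \qed

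\subsection{Proof of Proposition \ref{prop:larger}}
We first attach a curve to any $w_1,\dots,w_N\in\CF$. Each point of $Y(k)$ of height at most $A$ has coordinates in $\CO_k$ whose conjugates have absolute value at most $e^{O(A)}$. Choose three homogeneous coordinates which satisfy no relation on $Y$. There are more than $2N$ monomials of degree $b:=\lceil2\sqrt N\rceil$ in them. By Siegel's lemma, there is a non-zero form $\Phi$ of degree $b$ in these coordinates which vanishes at all the $w_i$, with coefficients in $\CO_k$ whose conjugates are at most $e^{O(bA)}$. It cuts out on $Y$ a curve $C$ of degree $O(\sqrt N)$.

For $y\in\CE$ off $C$, the value $\Phi(y)\in\CO_k$ is non-zero, of norm at most $e^{O(bA)}$. It is divisible by every prime modulo which $y$ is congruent to some $w_i$. Call such a prime \emph{hit}. For a suitable $C_0$, we have $\deg C\leqslant C_0\sqrt N$, and at most $Q$ primes are hit when $y\notin C$.

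Now draw $y\in\CE$ and $w_1,\dots,w_N\in\CF$ uniformly and independently. By the hypothesis on curves,
\begin{equation}\label{eq:hit}
\operatorname{Prob}(\text{more than $Q$ primes are hit})\leqslant\theta.
\end{equation}

(1) Fix $y$ and $4Q$ primes which are heavy for it. Each is hit with probability at least $1-(1-1/N)^N>\frac12$. The number of them that are hit has mean at least $2Q$ and is at most $4Q$. So it exceeds $Q$ with probability at least $\frac14$. Now apply \eqref{eq:hit}.

(2) Let $u$ be the proportion in question. Call an index $i$ \emph{isolated} if there is a prime modulo which $y$ is congruent to $w_i$ and to no $w_l$ with $l\neq i$. Distinct isolated indices give distinct hit primes. By \eqref{eq:hit}, the mean number of isolated indices is at most $Q+\theta N$.

On the other hand, condition on a pair $(y,w_i)$ which is congruent modulo a light prime, and fix one such prime. The other $w_l$ all avoid the class of $y$ with probability at least $(1-1/N)^{N-1}>\frac13$. Hence $Nu/3\leqslant Q+\theta N$. \qed

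\section{Applications to rational points with local conditions}\label{se:appl}
We return to Setting \ref{set:X}. By (F1), applied to the hyperbolic space of $\Pic(\overline X)$ with the base point given by $H_X$, every orbit is equidistributed in its image in each finite set $\CX(\CO_S/\mathfrak l)$. So the points $\gamma x$ are equidistributed in $X(\RA_k^S)$ with respect to $\mu_x$.

\subsection{Purity of equidistribution}
In this subsection $x$ has Zariski dense orbit.

\begin{lemma}\label{le:null}
For every closed subset $C\subsetneq X$ and every $\pp\notin S$, the adelic points whose $\pp$-component lies in $C$ form a $\mu_x$-null set.
\end{lemma}
\begin{proof}
Otherwise take an irreducible $C$ of positive measure and of least dimension. Its distinct translates have equal measure and meet in null sets, so there are finitely many. Their union $C^*$ is $\Gamma$-stable, and $C^*(k_\pp)$ contains a point $y$ of the closure of $\Gamma x$. As $\Gamma$ preserves congruences modulo all powers of $\pp$, the point $x$ lies in the closure of $\Gamma y$. Thus $\Gamma x\subset C^*$, a contradiction.
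\end{proof}

The next argument is the usual passage to infinitely many local conditions; compare \cite[\S3.1]{Hua}.

\begin{proposition}\label{prop:product}
For $\pp\notin S$, let $\Omega_\pp\subset X(k_\pp)$ be a Borel set whose boundary lies in a proper closed subset of $X$. Assume that $\Omega_\pp\supset\CW(\CO_\pp)$ for almost all $\pp$. Put $\Omega:=\prod_{\pp\notin S}\Omega_\pp$. Then $\{\gamma:\gamma x\in\Omega\}$ has density $\mu_x(\Omega)$.
\end{proposition}
\begin{proof}
Let $\Omega^M\supset\Omega$ be defined by the conditions with $\Nm\pp\leqslant M$. Its boundary is null by Lemma \ref{le:null}, so $\{\gamma:\gamma x\in\Omega^M\}$ has density $\mu_x(\Omega^M)$. This decreases to $\mu_x(\Omega)$. By Theorem \ref{thm:sieve}, the upper density of $\{\gamma:\gamma x\in\Omega^M\setminus\Omega\}$ tends to $0$.
\end{proof}

\begin{proof}[Proof of the Main Theorem (1)]
Apply Proposition \ref{prop:product} with $\Omega_\pp=W(k_\pp)$ for $\Nm\pp\leqslant M$ and $\Omega_\pp=\CW(\CO_\pp)$ otherwise. The elements with $\gamma x\in Z$ have density zero by Lemma \ref{le:null}. So Theorem \ref{thm:sieve} gives $\mu_x(\Omega)\to1$, and $W(\RA_k^S)$ has full measure.

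Proposition \ref{prop:product} also applies to the compact open product sets of $W(\RA_k^S)$. They form a countable basis which is stable under intersection. Convergence on such a basis, to a probability measure, implies weak convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibration}]
Take $\Omega_\pp=f(V(k_\pp))$. This set is closed, and it is open over the locus where $f$ is smooth. By \cite[Proposition 4.1]{LS}, there is $Z\subset X$ of codimension at least two such that $\Omega_\pp\supset\CW(\CO_\pp)$ for almost all $\pp$. Proposition \ref{prop:product} gives the density. Theorem \ref{thm:sieve} shows that it tends to $1$ as $S$ increases.
\end{proof}

\subsection{Purity of strong approximation}
\begin{theorem}\label{thm:purity}
In Setting \ref{set:X}, assume that the closure $\mathfrak{C}$ of $X(k)$ in $X(\RA_k^S)$ is open. Let $Z\subset X$ be a finite closed subset, all of whose geometric points have Zariski dense orbit. Then $W(k)$ is dense in $\mathfrak{C}\cap W(\RA_k^S)$ for the topology of $W(\RA_k^S)$.
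\end{theorem}

\begin{proof}[Proof of the Main Theorem (2) assuming Theorem \ref{thm:purity}]
The first assertion is the case $\mathfrak{C}=X(\RA_k^S)$. For a K3 surface, $\Br(X)$ is finite modulo constants \cite{SZ}. So the projection of the Brauer--Manin set to $X(\RA_k^S)$ is open and closed. Moreover $\Br(W)=\Br(X)$ by purity. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:purity}]
Any neighbourhood of a point of $\mathfrak{C}\cap W(\RA_k^S)$ contains a set
$$U=\prod_{\pp\in S_1}U_\pp\times\prod_{\pp\notin S\cup S_1}\CW(\CO_\pp),$$
where $S_1$ is finite and each $U_\pp\subset W(k_\pp)$ is a residue class modulo a power of $\pp$. After enlarging $S_1$ and shrinking the $U_\pp$, we may assume that
\begin{equation}\label{eq:S1}
\prod_{\pp\in S_1}U_\pp\times\prod_{\pp\notin S\cup S_1}\CX(\CO_\pp)\subset\mathfrak{C},\qquad\sum_{\pp\notin S\cup S_1}\frac{\#\CZ(\BF_\pp)}{\#\CX(\BF_\pp)}<\frac14.
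\end{equation}
The second condition uses the Lang--Weil estimate. The subgroup $\Gamma'\subset\Gamma$ preserving every $U_\pp$ has finite index, so it is also as in Setting \ref{set:X}.

Apply Theorem \ref{thm:modp} to $\Gamma'$ and to the points of $Z$, over a field where they are rational. We obtain a finite set of primes $S_2$, disjoint from $S\cup S_1$, such that
\begin{equation}\label{eq:S2}
\sum_{\pp\notin S\cup S_1\cup S_2}\ \sum_{\zeta\in\CZ(\BF_\pp)}\frac{1}{\#(\Gamma'\zeta)}<\frac14.
\end{equation}
By \eqref{eq:S1}, less than a quarter of the elements of $\prod_{\pp\in S_2}\CX(\BF_\pp)$ have a component in $\CZ$. The same is then true of at least one $\Gamma'$-orbit in this product.

By \eqref{eq:S1} and Hensel's lemma, there is $x\in X(k)$ which lies in every $U_\pp$ and reduces into that orbit. Such points are Zariski dense, because they are dense in a non-empty adelic open set. By Lemma \ref{le:reduction} and Corollary \ref{co:dense}, we may choose $x$ with Zariski dense orbit.

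We now count the $\gamma\in\Gamma'$ for which $\gamma x$ reduces into $\CZ$ at some $\pp\notin S\cup S_1$. The primes of $S_2$ together give density less than $\frac14$, by the choice of $x$. Any other single prime gives density at most $\sum_{\zeta\in\CZ(\BF_\pp)}1/\#(\Gamma'\zeta)$. By \eqref{eq:S2}, those of norm at most $M$ give density less than $\frac14$, whatever $M$ is. By Theorem \ref{thm:sieve}, those of norm greater than $M$ give upper density less than $\frac14$ once $M$ is large.

Hence some $\gamma\in\Gamma'$ lies in none of these three sets, and then $\gamma x\in W(k)\cap U$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AR} N. Ailon and Z. Rudnick, \emph{Torsion points on curves and common divisors of $a^k-1$ and $b^k-1$}, Acta Arith. 113 (2004).
\bibitem{Bar} A. Baragar, \emph{Rational points on K3 surfaces in $\BP^1\times\BP^1\times\BP^1$}, Math. Ann. 305 (1996).
\bibitem{BJL} F. Bartsch, A. Javanpeykar and A. Levin, \emph{Symmetric products and puncturing Campana-special varieties}, arXiv:2412.14931.
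\bibitem{Bow} B. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993).
\bibitem{BHB} T. Browning and R. Heath-Brown, \emph{The geometric sieve for quadrics}, Forum Math. 33 (2021).
\bibitem{BCZ} Y. Bugeaud, P. Corvaja and U. Zannier, \emph{An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. 243 (2003).
\bibitem{CD} S. Cantat and R. Dujardin, \emph{Finite orbits for large groups of automorphisms of projective surfaces}, Compos. Math. 160 (2024).
\bibitem{CH} Y. Cao and Z. Huang, \emph{Arithmetic purity of strong approximation for semi-simple simply connected groups}, Compos. Math. 156 (2020).
\bibitem{CLX} Y. Cao, Y. Liang and F. Xu, \emph{Arithmetic purity of strong approximation for homogeneous spaces}, J. Math. Pures Appl. 132 (2019).
\bibitem{DOP} F. Dal'bo, J.-P. Otal and M. Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000).
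\bibitem{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{Extremality and dynamically defined measures, part II: measures from conformal dynamical systems}, Ergodic Theory Dynam. Systems 41 (2021).
\bibitem{Dol} I. Dolgachev, \emph{On automorphisms of Enriques surfaces}, Invent. Math. 76 (1984).
\bibitem{Eke} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991).
\bibitem{FT} S. Filip and V. Tosatti, \emph{Canonical currents and heights for K3 surfaces}, Camb. J. Math. 11 (2023).
\bibitem{Gal} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).
\bibitem{HT} B. Hassett and Y. Tschinkel, \emph{Density of integral points on algebraic varieties}, in: Rational points on algebraic varieties, Progr. Math. 199, 2001.
\bibitem{Hua} Z. Huang, \emph{Equidistribution of rational points and the geometric sieve for toric varieties}, arXiv preprint, 2021.
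\bibitem{Huy} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge Univ. Press, 2016.
\bibitem{Kik} K. Kikuta, \emph{Geometrical finiteness for automorphism groups via cone conjecture}, arXiv preprint, 2024.
\bibitem{LS} D. Loughran and A. Smeets, \emph{Fibrations with few rational points}, Geom. Funct. Anal. 26 (2016).
\bibitem{MW} D. Masser and G. W\"ustholz, \emph{Zero estimates on group varieties I}, Invent. Math. 64 (1981).
\bibitem{Rob} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).
\bibitem{Sil} J. Silverman, \emph{Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups}, Monatsh. Math. 145 (2005).
\bibitem{SZ} A. Skorobogatov and Yu. Zarhin, \emph{A finiteness theorem for the Brauer group of abelian varieties and K3 surfaces}, J. Algebraic Geom. 17 (2008).
\bibitem{Sul} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).
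\bibitem{Wal} M. Walsh, \emph{The inverse sieve problem in high dimensions}, Duke Math. J. 161 (2012).
\bibitem{WXZ} D. Wei, F. Xu and Y. Zhu, \emph{Arithmetic purity of strong approximation for toric varieties with constant global sections}, arXiv:2608.28204.
\bibitem{Wit} O. Wittenberg, \emph{Rational points and zero-cycles on rationally connected varieties over number fields}, Proc. Sympos. Pure Math. 97.2, 2018.
\bibitem{Zh1} C. Zhang, \emph{Arithmetic purity of strong approximation for complete intersections of large dimension}, arXiv:2608.27027.
\bibitem{Zh2} C. Zhang, \emph{Arithmetic purity of strong approximation for certain del Pezzo varieties}, arXiv:2612.19883.
\end{thebibliography}
\end{document}
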